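\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Zp}{\mathbb{Z}_+}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Newt}{\mathrm{Newt}}
\newcommand{\Priv}{\mathrm{Priv}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\conv}{conv}

\title{The essential cover problem on hypercubes and grids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
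An essential cover of the hypercube $\{0,1\}^n$ is a family of affine hyperplanes covering all of its vertices, in which no hyperplane is redundant and every variable occurs. Linial and Radhakrishnan constructed such a cover with $\lceil n/2\rceil+1$ hyperplanes. Our main result is that their construction is optimal for every $n$. The best earlier lower bound known to us has order $(n/\log n)^{2/3}$. More generally, an essential cover of a finite grid $S_1\times\cdots\times S_n\subset\C^n$ has at least $1+\frac12\sum_j(|S_j|-1)$ members. The proof views the lattice points in the Newton polytope of a product of linear forms as in-degree vectors of orientations, and shows that each of them yields a non-zero coefficient once a linearly independent set of factors is replaced by variables. As a further application, we prove the weak 1-2-3 conjecture for $r$-uniform hypergraphs, and show that $r^2-r+1$ weights suffice in its strong version. The latter number is optimal whenever $r-1$ is a prime power.
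\end{abstract}

\section{Introduction}\label{sec:intro}

Essential covers were introduced by Linial and Radhakrishnan~\cite{LR} in 2005, as a way of asking how many hyperplanes it takes to cover the hypercube when all of its dimensions are involved. Without some restriction the question is trivial, since the two hyperplanes $x_1=0$ and $x_1=1$ contain every point of $\{0,1\}^n$. One classical restriction is to leave exactly one vertex uncovered, in which case Alon and F\"uredi~\cite{AF} showed that $n$ hyperplanes are needed.

In an \emph{essential} cover, every vertex is covered, every variable has a non-zero coefficient in at least one of the equations, and no hyperplane can be discarded. Let $e(n)$ be the least size of such a cover. Linial and Radhakrishnan showed that $e(n)\le\lceil n/2\rceil+1$. Lower bounds have been much harder to obtain, and have developed as follows.
\begin{itemize}
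\item In~\cite{LR}, it is shown that $e(n)=\Omega(\sqrt n)$.
\item In~\cite{Sax}, Saxton proved that $n+1$ hyperplanes are needed if all coefficients are non-negative, and conjectured a linear lower bound in general.
\item In~\cite{YY}, Yehuda and Yehudayoff obtained $e(n)=\Omega(n^{0.52})$.
\item In~\cite{ABM}, Araujo, Balogh and Mattos improved this to $\Omega\big(n^{5/9}/(\log n)^{4/9}\big)$.
\item In~\cite{SX}, Sauermann and Xu reached $\Omega\big(n^{2/3}/(\log n)^{2/3}\big)$. This is the best general bound of which we are aware.
\end{itemize}
Linear bounds are also known under other non-degeneracy assumptions, for instance when every variable occurs in every equation~\cite{IKV}; see also~\cite{SX2}. In this paper we solve the original problem exactly:
\[
e(n)=\lceil n/2\rceil+1\qquad\text{for all } n\ge1 .
\]

Our starting point is an idea from Selig's study of the stochastic sandpile model~\cite{Selig}. There, recurrent states are described by compatible orientations, or equivalently by one counting inequality for each set of vertices. The states of the Abelian model come from acyclic orientations, and on complete graphs the stochastic model fills in \emph{all} lattice points of their convex hull. Products of linear forms have the same structure. The vertices of the Newton polytope play the role of acyclic orientations, and their coefficients are non-zero. The other lattice points come from arbitrary orientations, and are recognised by counting inequalities, but their coefficients may cancel. This cancellation is what prevents the polynomial method from working when coefficients have mixed signs. We show that every lattice point can nevertheless be recovered, at the cost of replacing a linearly independent set of factors by variables.

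The proof of this fact uses the method of logarithmic forms of Esnault, Schechtman and Viehweg~\cite{ESV}. For the graph polynomial of Alon and Tarsi~\cite{AT}, a closely related result was recently obtained by Deng and Zhu~\cite{DZ}, who applied it to orientations with forbidden out-degrees. Here we need arbitrary linear forms. The passage from a matching condition to a bound on minimal covers follows the pattern of Tarsi's lemma on minimal unsatisfiable formulas (see~\cite{AL}), and of Saxton's argument in the non-negative case~\cite{Sax}.

The remaining sections are arranged as follows. Section~\ref{sec:prelim} sets up covers, orientations and polytopes, and states the published results that we use. In Section~\ref{sec:partial} we prove the statement about lattice points (Theorem~\ref{thm:partial}), and deduce a counting condition under which hyperplanes cannot cover a grid (Corollary~\ref{cor:avoid}). Section~\ref{sec:main} contains the lower bound for essential covers of all grids (Theorem~\ref{thm:main}), and the value of $e(n)$ (Corollary~\ref{cor:en}). In Section~\ref{sec:hyper} we apply the same condition to conjectures of Kalkowski, Karo\'nski and Pfender~\cite{KKP} and of Bennett, Dudek, Frieze and Helenius~\cite{BDFH} on hypergraph weightings (Theorems~\ref{thm:weak} and~\ref{thm:strong}). Section~\ref{sec:conc} closes with some questions.

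\section{Preliminaries}\label{sec:prelim}

We write $\N$ for the positive integers, $\Zp$ for the non-negative integers, and $[n]:=\{1,\ldots,n\}$. For a vector $c\in\R^n$ and $J\subseteq[n]$, we put $c(J):=\sum_{j\in J}c_j$. Inequalities between vectors are coordinatewise. For $k\in\Zp^n$, the coefficient of $x^k=x_1^{k_1}\cdots x_n^{k_n}$ in a polynomial $f$ is denoted $[x^k]f$.

Throughout, $A=(a_{ij})$ is a complex $m\times n$ matrix with no zero row, and
\[
\ell_i(x):=\sum_{j=1}^n a_{ij}x_j\qquad(i\in[m]).
\]
These forms need not be distinct. For $T\subseteq[m]$ and $U\subseteq[n]$, we write $A[T,U]$ for the corresponding submatrix, and set $\ell_T:=\prod_{i\in T}\ell_i$ and $x_U:=\prod_{j\in U}x_j$. The empty matrix has determinant $1$. For $Q\subseteq[m]$, let
\[
N(Q):=\{j\in[n] : a_{ij}\ne0\text{ for some }i\in Q\},
\]
and abbreviate $N(\{i\})$ to $N(i)$.

\subsection{Essential covers}\label{subsec:covers}

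A \emph{grid} is a set $S=S_1\times\cdots\times S_n$, where each $S_j\subset\C$ is finite with at least two elements. Its \emph{capacity vector} is $c\in\N^n$, given by $c_j:=|S_j|-1$.

\begin{definition}\label{def:essential}
Let $b_1,\ldots,b_m\in\C$. The hyperplanes $H_i=\{x : \ell_i(x)=b_i\}$, for $i\in[m]$, form an \emph{essential cover} of the grid $S$ if the following hold.
\begin{enumerate}[label=(E\arabic*), itemsep=1pt]
\item Every point of $S$ lies on some $H_i$.
\item Every variable occurs, that is, $N([m])=[n]$.
\item For each $i\in[m]$, some point of $S$ lies on $H_i$ and on no $H_{i'}$ with $i'\ne i$. We call it a \emph{private point} of $H_i$.
\end{enumerate}
\end{definition}

The number $e(n)$ refers to $S=\{0,1\}^n$ and real equations. Our lower bound will hold for complex equations as well. We recall the upper bound with its short proof.

\begin{proposition}[\cite{LR}]\label{pro:upper}
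For every $n\ge1$, we have $e(n)\le\lceil n/2\rceil+1$.
\end{proposition}

\begin{proof}
For $1\le i\le\lceil n/2\rceil$, let $H_i$ have equation $x_{2i-1}+x_{2i}=1$, where $x_{n+1}$ is read as $0$. Let $H_0$ have equation $\sum_{j=1}^n(-1)^jx_j=0$. A vertex which lies on no $H_i$ with $i\ge1$ satisfies $x_{2i-1}=x_{2i}$ for all $i$, so it lies on $H_0$. Every variable occurs in $H_0$. The origin is a private point of $H_0$, and the $(2i-1)$-th unit vector is a private point of $H_i$.
\end{proof}

\subsection{Orientations and polytopes}\label{subsec:orient}

Fix a vector of multiplicities $\alpha\in\N^m$. Consider the hypergraph on $[n]$ which has $\alpha_i$ copies of the edge $N(i)$ for each $i\in[m]$. To orient it, we choose a head in each copy. Only the number of times that each head is chosen will matter.

\begin{definition}\label{def:orient}
An \emph{$\alpha$-orientation} of $A$ is an $m\times n$ matrix $(o_{ij})$ of non-negative integers such that $o_{ij}=0$ whenever $a_{ij}=0$, and $\sum_j o_{ij}=\alpha_i$ for all $i$. Its \emph{in-degree vector} $k\in\Zp^n$ is given by $k_j:=\sum_i o_{ij}$. It is \emph{compatible} with $c\in\Zp^n$ if $k\le c$.
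\end{definition}

The \emph{Newton polytope} $\Newt(f)$ of a polynomial $f$ is the convex hull of the vectors $k$ with $[x^k]f\ne0$. The Newton polytope of a product is the Minkowski sum of those of its factors. Hence, writing $\mathbf e_1,\ldots,\mathbf e_n$ for the unit vectors,
\begin{equation}\label{eq:newton}
P_\alpha:=\prod_{i=1}^m\ell_i^{\alpha_i}
\qquad\text{satisfies}\qquad
\Newt(P_\alpha)=\sum_{i=1}^m\alpha_i\conv\{\mathbf e_j : j\in N(i)\}.
\end{equation}
The next statement is a standard consequence of Hall's theorem. It is the hypergraph counterpart of the descriptions of stochastically recurrent states in~\cite[Sections~2.3 and~4]{Selig}.

\begin{proposition}\label{pro:hall}
For $c\in\Zp^n$, the following are equivalent.
\begin{enumerate}[label=(\roman*), itemsep=1pt]
\item Some $\alpha$-orientation of $A$ is compatible with $c$.
\item Some point $z\in\Newt(P_\alpha)$ satisfies $z\le c$.
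\item For every $Q\subseteq[m]$, we have $c(N(Q))\ge\alpha(Q)$.
\end{enumerate}
Moreover, the lattice points of $\Newt(P_\alpha)$ are exactly the in-degree vectors of the $\alpha$-orientations of $A$.
\end{proposition}

\begin{proof}
By~\eqref{eq:newton}, every in-degree vector lies in $\Newt(P_\alpha)$, so (i) implies (ii). The same equation gives $z(N(Q))\ge\alpha(Q)$ for every $z\in\Newt(P_\alpha)$, so (ii) implies (iii).

Assume (iii). Form a bipartite graph with $\alpha_i$ copies of each row $i$ and $c_j$ copies of each column $j$, joining copies of $i$ and $j$ when $a_{ij}\ne0$. Hall's theorem gives a matching which covers all copies of rows. Counting its edges between copies of $i$ and $j$ defines an $\alpha$-orientation compatible with $c$.

Finally, if $c$ is a lattice point of $\Newt(P_\alpha)$, then (ii) holds, so some in-degree vector $k$ satisfies $k\le c$. Both vectors have coordinate sum $\alpha([m])$, and therefore $k=c$.
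\end{proof}

\begin{remark}\label{rem:triangle}
Let the forms be $x_u-x_v$ for the edges $uv$ of a graph, with all $\alpha_i=1$, and join a sink to every vertex. The lattice points above are then the minimal stochastically recurrent states of~\cite{Selig}. For a triangle, the point $(1,1,1)$ comes from the two cyclic orientations. Their contributions cancel:
\[
[x_1x_2x_3]\,(x_1-x_2)(x_2-x_3)(x_3-x_1)=0.
\]
\end{remark}

\subsection{The Combinatorial Nullstellensatz}\label{subsec:CN}

Non-zero coefficients produce uncovered points by the following result.

\begin{theorem}[{Alon~\cite[Theorem~1.2]{Alon}}]\label{thm:CN}
Let $S$ be a grid with capacity vector $c$, and let $f\in\C[x_1,\ldots,x_n]$. Suppose that $[x^k]f\ne0$ for some $k\le c$ with $k([n])=\deg f$. Then $f$ is non-zero at some point of $S$.
\end{theorem}

\subsection{Logarithmic forms}\label{subsec:log}

Let
\[
Y:=\{x\in\C^n : x_1\cdots x_n\,\ell_1(x)\cdots\ell_m(x)\ne0\}.
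\]
Write $\dlog h:=dh/h$, and let $W^p$ be the complex vector space spanned by all wedge products of $p$ of the forms
\begin{equation}\label{eq:dlogs}
\dlog\ell_1,\ldots,\dlog\ell_m,\quad\dlog x_1,\ldots,\dlog x_n .
\end{equation}

By resolution of singularities~\cite{Hir}, $Y$ is a Zariski open subset of a smooth projective variety $X$ such that $D:=X\setminus Y$ is a simple normal crossing divisor. We fix such an $X$, and work in the analytic topology. Near any point of $X$ there are coordinates $t_1,\ldots,t_n$ in which the components of $D$ through that point are $t_1=0,\ldots,t_s=0$. We call the wedge products of
\[
\frac{dt_1}{t_1},\ldots,\frac{dt_s}{t_s},\ dt_{s+1},\ldots,dt_n
\]
the \emph{basic forms}. The sheaf $\Omega^p(\log D)$ of \emph{logarithmic $p$-forms} is locally free over the holomorphic functions, with the basic $p$-forms as a basis.

A rational function $h$ with no zeros or poles on $Y$ is locally a Laurent monomial in $t_1,\ldots,t_s$ times a nowhere vanishing holomorphic function. Thus $\dlog h$ is logarithmic, and $W^p\subseteq H^0(X,\Omega^p(\log D))$. We use two classical theorems.

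\begin{theorem}[Brieskorn~\cite{Bri}]\label{thm:brieskorn}
For every $p$, the de Rham classes of the forms in $W^p$ span $H^p(Y,\C)$.
\end{theorem}

\begin{theorem}[{Deligne~\cite[Corollaire~3.2.13]{Del}}]\label{thm:deligne}
For every $r$, we have
\[
\dim H^r(Y,\C)=\sum_{p+q=r}\dim H^q(X,\Omega^p(\log D)).
\]
\end{theorem}

The following consequence was observed in~\cite{ESV}.

\begin{corollary}\label{cor:vanishing}
For every $p$, we have $H^0(X,\Omega^p(\log D))=W^p$, and $H^q(X,\Omega^p(\log D))=0$ for all $q>0$.
\end{corollary}

\begin{proof}
For every $r$, Theorem~\ref{thm:brieskorn} gives
\[
\dim H^r(Y,\C)\le\dim W^r\le\dim H^0(X,\Omega^r(\log D)).
\]
By Theorem~\ref{thm:deligne}, both inequalities are equalities, and all the terms with $q>0$ in that theorem vanish.
\end{proof}

We also need three standard properties of the hypercohomology $\HH^r$ of a bounded complex of sheaves $\K^\bullet$ (see~\cite[Chapter~8]{Voisin}).
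\begin{enumerate}[label=(H\arabic*), itemsep=1pt]
\item An inclusion of complexes whose quotient is exact induces isomorphisms on hypercohomology.
\item A closed global section of $\K^r$ defines a class in $\HH^r$, compatibly with maps of complexes and with restriction to open sets. If no $\K^p$ has cohomology in positive degree, then every class arises in this way.
\item The hypercohomology of the holomorphic de Rham complex of $Y$ is $H^\bullet(Y,\C)$, and the class of a closed holomorphic form is its de Rham class.
\end{enumerate}

\section{Partial products of linear forms}\label{sec:partial}

Remark~\ref{rem:triangle} shows that a lattice point of $\Newt(P_\alpha)$ can have coefficient zero. In this section we show that the cancellation can always be undone by changing a small part of the product.

\subsection{The result and its consequences}\label{subsec:partial_statement}

\begin{theorem}\label{thm:partial}
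Let $\alpha\in\N^m$, let $k$ be a lattice point of $\Newt(P_\alpha)$, and let $i_0\in[m]$. There exist $T\subseteq[m]\setminus\{i_0\}$ and $U\subseteq[n]$, with $|T|=|U|$, such that
\begin{equation}\label{eq:partial}
\det A[T,U]\ne0\qquad\text{and}\qquad[x^k]\,\frac{x_U\,P_\alpha}{\ell_T}\ne0 .
\end{equation}
\end{theorem}

In words, we replace at most one copy of each factor by a variable, and we may protect one factor from being replaced at all. In the example of Remark~\ref{rem:triangle}, replacing $x_3-x_1$ by $x_1$ changes the coefficient of $x_1x_2x_3$ from $0$ to $1$.

To keep every factor, we simply start with two copies of each unprotected one.

\begin{corollary}\label{cor:avoid}
Let $S$ be a grid with capacity vector $c$. Suppose that
\begin{equation}\label{eq:avoid}
c(N(Q))\ge2|Q|\ \text{ for all }Q\subsetneq[m],\qquad\text{and}\qquad c(N([m]))\ge2m-1 .
\end{equation}
Then, for all $b_1,\ldots,b_m\in\C$, there is a point $v\in S$ such that $\ell_i(v)\ne b_i$ for every $i\in[m]$.
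\end{corollary}

\begin{proof}
Take $i_0=1$ and $\alpha=(1,2,\ldots,2)$. By~\eqref{eq:avoid} and Proposition~\ref{pro:hall}, there is a lattice point $k\le c$ in $\Newt(P_\alpha)$. Let $T$ and $U$ be given by Theorem~\ref{thm:partial}. Since $1\notin T$, the polynomial $F:=\ell_1\cdots\ell_m$ divides $x_UP_\alpha/\ell_T$.

Any monomial occurring in a multiple of $F$ is divisible by a monomial occurring in $F$. Hence $[x^{k'}]F\ne0$ for some $k'\le k\le c$. As $F$ is the top-degree part of $\prod_i(\ell_i-b_i)$, the result follows from Theorem~\ref{thm:CN}.
\end{proof}

\begin{remark}\label{rem:per}
Take $m=n$ and $\alpha=k=(1,\ldots,1)$ in Theorem~\ref{thm:partial}. We find that a complex square matrix with no zero on its diagonal has a non-singular square submatrix, possibly empty, whose complementary submatrix has non-zero permanent.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:partial}}\label{subsec:partial_proof}

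We keep the notation of Section~\ref{subsec:log}. By Proposition~\ref{pro:hall}, the lattice point $k$ is the in-degree vector of an $\alpha$-orientation $(o_{ij})$. Define
\begin{equation}\label{eq:Phi}
\Phi:=\frac{P_\alpha}{x^k}=\prod_{i,j}\left(\frac{\ell_i}{x_j}\right)^{o_{ij}},
\qquad
\eta:=\dlog x_1\wedge\cdots\wedge\dlog x_n .
\end{equation}
The function $\Phi$ has no zeros or poles on $Y$. For each irreducible component $E$ of $D$, let $\nu_E:=\ord_E\Phi$ be its order of vanishing along $E$, which is negative at a pole.

We will show that $\eta$ is cohomologous on $Y$ to $\Phi\omega$ for some $\omega\in W^n$, and then extract coefficients by integrating over a torus. The orientation is used only in the first lemma.

\begin{lemma}\label{lem:nopole}
If $\nu_E>0$, then $\eta$ has no pole along $E$.
\end{lemma}

\begin{proof}
By~\eqref{eq:Phi}, there is a pair $(i,j)$ with $o_{ij}>0$ and $\ord_E(\ell_i/x_j)\ge1$. Since $o_{ij}>0$, we have $a_{ij}\ne0$. Let $\eta'$ be obtained from $\eta$ by replacing the factor $\dlog x_j$ with $\dlog\ell_i$. Expanding $d\ell_i$ gives $\eta'=(a_{ij}x_j/\ell_i)\,\eta$, that is,
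\[
\eta=\frac1{a_{ij}}\cdot\frac{\ell_i}{x_j}\cdot\eta' .
\]
The form $\eta'$ lies in $W^n$, so it has at most a simple pole along $E$. The zero of $\ell_i/x_j$ removes this pole.
\end{proof}

Let $\beta=(\beta_E)$ be a vector of integers indexed by the components of $D$. We define $\K^p(\beta)$ to be the sheaf of meromorphic $p$-forms on $X$ which are locally $t^\beta$ times a logarithmic form. Here $t^\beta=t_1^{\beta_1}\cdots t_s^{\beta_s}$, where $\beta_i$ is the entry of $\beta$ at the component $t_i=0$. If $f$ is holomorphic and $\sigma$ is a basic form, then
\[
d(t^\beta f\sigma)=t^\beta\left(df+f\sum_{i=1}^s\beta_i\frac{dt_i}{t_i}\right)\wedge\sigma .
\]
Thus $\K^\bullet(\beta)$ is a complex under $d$. Its restriction to $Y$ is the holomorphic de Rham complex of $Y$. The next lemma is standard (compare~\cite[Section~2]{EV}), and we include the proof.

\begin{lemma}\label{lem:shift}
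Suppose that $\beta_E\ne0$, and let $\beta'$ be obtained from $\beta$ by increasing $\beta_E$ by one. Then the quotient complex $\K^\bullet(\beta)/\K^\bullet(\beta')$ is exact.
\end{lemma}

\begin{proof}
The statement is local, and the quotient is zero away from $E$. Near a point of $E$, choose coordinates in which $E$ is $t_1=0$, so that $\K^\bullet(\beta')=t_1\K^\bullet(\beta)$.

Let $\iota$ be contraction with the vector field $t_1\,\partial/\partial t_1$. It is linear over functions, and it sends each basic form to zero or, up to sign, to a basic form. It therefore preserves both complexes and acts on the quotient. The operator $d\iota+\iota d$ is the Lie derivative along this vector field, and it annihilates basic forms. Hence
\[
(d\iota+\iota d)(t^\beta f\sigma)=t^\beta\left(\beta_Ef+t_1\frac{\partial f}{\partial t_1}\right)\sigma .
\]
On the quotient, this is multiplication by $\beta_E$. A closed local section $\tau$ of the quotient therefore equals $d(\iota\tau/\beta_E)$.
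\end{proof}

\begin{lemma}\label{lem:class}
There exists $\omega\in W^n$ such that $\eta$ and $\Phi\omega$ have the same class in $H^n(Y,\C)$.
\end{lemma}

\begin{proof}
Put $\beta_E:=\min(\nu_E,1)$ for every component $E$. A meromorphic $n$-form which is holomorphic on $Y$ is a section of $\K^n(\beta)$ precisely when its order along each $E$ is at least $\beta_E-1$. The form $\eta$ has this property. Indeed, if $\nu_E\le0$ it is enough that $\eta$ has at most a simple pole along $E$, and if $\nu_E>0$ we apply Lemma~\ref{lem:nopole}. Since $\eta$ is closed, it defines a class in $\HH^n(X,\K^\bullet(\beta))$.

We can pass from $\beta$ to $\nu$ by repeatedly increasing by one an entry which is already positive. By Lemma~\ref{lem:shift} and (H1), the inclusion $\K^\bullet(\nu)\subseteq\K^\bullet(\beta)$ therefore induces an isomorphism
\begin{equation}\label{eq:iso}
\HH^n(X,\K^\bullet(\nu))\ \xrightarrow{\ \sim\ }\ \HH^n(X,\K^\bullet(\beta)).
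\end{equation}

Locally, $\Phi$ is $t^\nu$ times a nowhere vanishing holomorphic function. So, for each $p$, multiplication by $\Phi$ is an isomorphism of sheaves from $\Omega^p(\log D)$ to $\K^p(\nu)$. By Corollary~\ref{cor:vanishing}, the sheaf $\K^p(\nu)$ has no cohomology in positive degree, and its space of global sections is $\Phi W^p$. By (H2), every class on the left-hand side of~\eqref{eq:iso} is represented by an element of $\Phi W^n$.

Consequently there is some $\omega\in W^n$ such that $\eta$ and $\Phi\omega$ define the same class in $\HH^n(X,\K^\bullet(\beta))$. Restricting to $Y$ and applying (H3) proves the lemma.
\end{proof}

We can now finish the proof of Theorem~\ref{thm:partial}. For $\varepsilon>0$, consider the torus
\[
\Gamma:=\{x\in\C^n : |x_j|=\varepsilon^j\text{ for all }j\in[n]\}.
\]
If $\varepsilon$ is small enough, then on $\Gamma$ the first non-zero term of each $\ell_i$ is larger in modulus than the sum of the remaining terms. Thus $\Gamma\subset Y$. For a Laurent polynomial $g$, the integral $\int_\Gamma g\eta$ is $(2\pi\mathrm i)^n$ times the constant term of $g$. In particular, Lemma~\ref{lem:class} gives
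\[
\int_\Gamma\Phi\omega=\int_\Gamma\eta\ne0 .
\]
By linearity, there is a single wedge product $\omega_1$ of $n$ forms from the list~\eqref{eq:dlogs} such that $\int_\Gamma\Phi\omega_1\ne0$.

We claim that $\omega_1$ can be chosen without using the entry $\dlog\ell_{i_0}$ of this list. Suppose that it uses that entry, so that $\omega_1=\pm\dlog\ell_{i_0}\wedge\omega'$, where $\omega'$ is a wedge product of $n-1$ other entries. The form $\omega'$ is closed, so Stokes' theorem gives
\[
0=\int_\Gamma d(\Phi\omega')
=\sum_{i=1}^m\alpha_i\int_\Gamma\Phi\,\dlog\ell_i\wedge\omega'
-\sum_{j=1}^nk_j\int_\Gamma\Phi\,\dlog x_j\wedge\omega' .
\]
The term with $i=i_0$ is non-zero, so some other term is non-zero too. We take its wedge product as the new $\omega_1$, which proves the claim.

The factors of $\omega_1$ are now $\dlog\ell_i$ for $i\in T$ and $\dlog x_j$ for $j\notin U$, for some sets $T\subseteq[m]\setminus\{i_0\}$ and $U\subseteq[n]$ of equal size. Expanding the wedge product gives
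\[
\omega_1=\pm\det A[T,U]\,\frac{x_U}{\ell_T}\,\eta .
\]
Since every $\alpha_i$ is positive, $P_\alpha/\ell_T$ is a polynomial. We conclude that
\[
0\ne\int_\Gamma\Phi\omega_1=\pm(2\pi\mathrm i)^n\det A[T,U]\cdot[x^k]\,\frac{x_U\,P_\alpha}{\ell_T},
\]
which is~\eqref{eq:partial}. \qed

\section{Determination of $e(n)$}\label{sec:main}

We now turn to essential covers. The bound that we prove applies to every grid, and to every subfamily of the cover.

\subsection{The result and its consequences}\label{subsec:main_statement}

For $R\subseteq[m]$, let
\[
\Priv(R):=[n]\setminus N([m]\setminus R)
\]
be the set of variables which occur in no equation outside $R$. For an essential cover, we have $\Priv([m])=[n]$ and, by (E2), $\Priv(\emptyset)=\emptyset$.

\begin{theorem}\label{thm:main}
Let $H_1,\ldots,H_m$ be an essential cover of a grid $S\subset\C^n$ with capacity vector $c$. Then every non-empty set $R\subseteq[m]$ satisfies
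\begin{equation}\label{eq:main}
c(\Priv(R))\le2|R|-2 .
\end{equation}
In particular,
\begin{equation}\label{eq:main_total}
m\ge1+\frac12\sum_{j=1}^n\big(|S_j|-1\big).
\end{equation}
\end{theorem}

For the hypercube, Inequality~\eqref{eq:main_total} reads $m\ge n/2+1$. Since $m$ is an integer, this matches Proposition~\ref{pro:upper}.

\begin{corollary}\label{cor:en}
For every $n\ge1$, the minimum number of hyperplanes in an essential cover of $\{0,1\}^n$ is $\lceil n/2\rceil+1$.
\end{corollary}

\begin{remark}\label{rem:skew}
If every variable occurs in every equation of a cover of $\{0,1\}^n$, then any minimal subcover is essential. Corollary~\ref{cor:en} thus contains the lower bound $n/2+1$ of Ivanisvili, Klein and Vershynin~\cite{IKV} for such covers.
\end{remark}

\begin{remark}\label{rem:roots}
Inequality~\eqref{eq:main_total} is also attained on larger grids. Let $n$ be even, let $q\ge2$, and let each $S_j$ be the set of $q$-th roots of unity. Take the hyperplanes $x_{2i}=\zeta x_{2i-1}$, for $i\in[n/2]$ and all $q$-th roots of unity $\zeta\ne1$, together with $\sum_j(-1)^jx_j=0$. As in Proposition~\ref{pro:upper}, these $1+n(q-1)/2$ hyperplanes cover $S$. The point $(1,\ldots,1)$ is private for the last one, and changing its coordinate $x_{2i}$ to $\zeta$ gives a private point for $x_{2i}=\zeta x_{2i-1}$.
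\end{remark}

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:main_proof}

Suppose that~\eqref{eq:main} fails, and let $R$ be minimal for inclusion among the non-empty sets for which it does. Writing $J:=\Priv(R)$, we have
\begin{equation}\label{eq:bad}
c(J)\ge2|R|-1 .
\end{equation}
We will use the variables in $J$ to escape from all the hyperplanes in $R$.

We first check that the matrix $A[R,J]$ satisfies Condition~\eqref{eq:avoid}. Let $Q\subseteq R$ be non-empty. The variables of $J$ which occur in no equation of $Q$ are exactly those of $\Priv(R\setminus Q)$. Therefore
\[
c(J\cap N(Q))=c(J)-c(\Priv(R\setminus Q)).
\]
If $Q=R$, this is at least $2|R|-1$, by~\eqref{eq:bad} and because $\Priv(\emptyset)=\emptyset$. Otherwise $R\setminus Q$ is a non-empty proper subset of $R$, so it satisfies~\eqref{eq:main}, and
\[
c(J\cap N(Q))\ge(2|R|-1)-(2|R\setminus Q|-2)=2|Q|+1 .
\]
This proves Condition~\eqref{eq:avoid}. Taking $|Q|=1$ also shows that $A[R,J]$ has no zero row.

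By (E3), we can choose a private point $u\in S$ of some hyperplane in $R$. Apply Corollary~\ref{cor:avoid} to the matrix $A[R,J]$, the grid $\prod_{j\in J}S_j$, and the constants
\[
b_i-\sum_{j\notin J}a_{ij}u_j\qquad(i\in R).
\]
We obtain a point $v\in S$ which agrees with $u$ outside $J$, and lies on no $H_i$ with $i\in R$.

If $i\notin R$, then $\ell_i$ involves no variable of $J$, so $\ell_i(v)=\ell_i(u)\ne b_i$. Thus $v$ lies on none of the hyperplanes, contradicting (E1). This proves~\eqref{eq:main}, and the case $R=[m]$ is~\eqref{eq:main_total}. \qed

\section{Edge weightings of uniform hypergraphs}\label{sec:hyper}

This section gives a second application of Corollary~\ref{cor:avoid}. Let $r\ge3$, and let $G=(V,\mathcal E)$ be a finite $r$-uniform hypergraph without repeated edges. We write $\mathcal E(v)$ for the set of edges containing $v$, and $d(v):=|\mathcal E(v)|$. Given weights $(x_f)_{f\in\mathcal E}$, put
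\[
s(v):=\sum_{f\in\mathcal E(v)}x_f .
\]
The weighting is \emph{weak} if $s$ is non-constant on every edge, and \emph{strong} if $s$ is injective on every edge. A weak weighting can only exist if no edge is \emph{isolated}, that is, disjoint from all the others. For strong weightings one assumes that $G$ is \emph{nice}, meaning that $\mathcal E(u)\ne\mathcal E(v)$ whenever $u\ne v$.

For graphs, the 1-2-3 conjecture of Karo\'nski, {\L}uczak and Thomason~\cite{KLT} was proved by Keusch~\cite{Keusch}. Kalkowski, Karo\'nski and Pfender~\cite{KKP} showed that the weights $1,\ldots,\max(5,r+1)$ suffice for a weak weighting when there is no isolated edge. They conjectured that $1,2,3$ suffice for $r=3$, and Bennett, Dudek, Frieze and Helenius~\cite{BDFH} made the same conjecture for all $r\ge3$. We prove it, with arbitrary lists of positive weights.

\begin{theorem}\label{thm:weak}
Let $G$ be an $r$-uniform hypergraph with no isolated edge, and give each edge $f$ a set $S_f$ of three positive reals. Then $G$ has a weak weighting with $x_f\in S_f$ for all $f$.
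\end{theorem}

\begin{proof}
Suppose that an edge $e$ contains a vertex $u$ of degree one. Since $e$ is not isolated, it also contains a vertex $v$ of larger degree, and $s(u)=x_e<s(v)$ for all positive weights. We therefore only need to treat the set $\mathcal F$ of edges whose vertices all have degree at least two, and we may assume that it is non-empty.

Let each $e\in\mathcal F$ send, through each vertex $v\in e$, a mass of $1/\big(r(d(v)-1)\big)$ to each other edge containing $v$. Every edge of $\mathcal F$ sends total mass $1$. Every edge receives at most $1/r$ through each of its vertices, hence at most $1$ in total. So any $t$ edges of $\mathcal F$ send mass to at least $t$ edges. By Hall's theorem, there is an injection $\varphi:\mathcal F\to\mathcal E$ with $\varphi(e)\ne e$ and $\varphi(e)\cap e\ne\emptyset$.

The edges $e$ and $\varphi(e)$ are distinct and have the same size, so we can choose $u_e\in e\cap\varphi(e)$ and $v_e\in e\setminus\varphi(e)$. The variable $x_{\varphi(e)}$ occurs in the linear form $\ell_e:=s(u_e)-s(v_e)$. As $\varphi$ is injective and every capacity equals $2$, these forms satisfy~\eqref{eq:avoid}. Corollary~\ref{cor:avoid} gives weights for which $s(u_e)\ne s(v_e)$ for all $e\in\mathcal F$.
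\end{proof}

It was also conjectured in~\cite{BDFH} that there is a number $w(r)$ such that every nice $r$-uniform hypergraph has a strong weighting from $\{1,\ldots,w(r)\}$.

\begin{theorem}\label{thm:strong}
Let $G$ be a nice $r$-uniform hypergraph, and give each edge $f$ a set $S_f$ of $r^2-r+1$ positive reals. Then $G$ has a strong weighting with $x_f\in S_f$ for all $f$.
\end{theorem}

\begin{proof}
For $u\in V$, let $M(u)$ be the set of vertices which lie in some, but not all, of the edges containing $u$. We claim that there is a map $\varphi_u:M(u)\to\mathcal E(u)$ which takes each value at most $r-1$ times, and satisfies $v\notin\varphi_u(v)$ for all $v$.

By Hall's theorem, it is enough to show that each non-empty $Q\subseteq M(u)$ has size at most $(r-1)t$, where $t$ is the number of edges of $\mathcal E(u)$ which do not contain all of $Q$. We have $t\ge1$ by the definition of $M(u)$. If some edge of $\mathcal E(u)$ contains $Q$, then $|Q|\le r-1$. Otherwise $t=d(u)$, and $|Q|\le|M(u)|\le(r-1)d(u)$. The claim follows.

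Let $u\ne v$ lie in a common edge. If one of $\mathcal E(u)$ and $\mathcal E(v)$ contains the other, then the inclusion is strict because $G$ is nice, and $s(u)\ne s(v)$ for all positive weights. For each remaining pair $\{u,v\}$, we have $v\in M(u)$ and $u\in M(v)$, and we introduce the form $s(u)-s(v)$. We may assume that there is at least one such pair.

The variables indexed by $\varphi_u(v)$ and $\varphi_v(u)$ both occur in $s(u)-s(v)$. Give this form multiplicity two, and choose these two variables as its heads. In the resulting orientation, the variable $x_f$ has in-degree at most
\[
\sum_{u\in f}|\varphi_u^{-1}(f)|\le r(r-1)=|S_f|-1 .
\]
The orientation is thus compatible with the capacity vector. Proposition~\ref{pro:hall} gives~\eqref{eq:avoid}, and Corollary~\ref{cor:avoid} gives weights at which all of our forms are non-zero.
\end{proof}

\begin{remark}\label{rem:sharp_hyper}
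By the constructions in~\cite[Theorem~1.1]{BDFH}, the weights $1,2$ do not suffice in Theorem~\ref{thm:weak} for any $r\ge3$, and the weights $1,\ldots,r^2-r$ do not suffice in Theorem~\ref{thm:strong} when $r-1$ is a prime power. For these $r$, the least possible value of $w(r)$ is therefore exactly $r^2-r+1$. The same theorem gives the lower bound $(1-o(1))r^2$ for general $r$, so Theorem~\ref{thm:strong} is asymptotically optimal.
\end{remark}

\section{Conclusion and open questions}\label{sec:conc}

We have shown that every lattice point in the Newton polytope of a product of linear forms carries a non-zero coefficient, after a linearly independent set of factors has been replaced by variables (Theorem~\ref{thm:partial}). This turns the counting inequalities which describe orientations into a criterion for a grid to escape a family of hyperplanes. We used it to determine the minimum size of an essential cover of the hypercube (Corollary~\ref{cor:en}), and to settle the weak and strong weighting conjectures for uniform hypergraphs (Theorems~\ref{thm:weak} and~\ref{thm:strong}).

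A first question is to describe the essential covers which attain the bound. A related one concerns real grids with more than two points on each axis. The examples of Remark~\ref{rem:roots} use roots of unity, and we do not know how far Inequality~\eqref{eq:main_total} is from the truth for $\{1,\ldots,q\}^n$ with $q\ge3$.

Characteristic zero enters our proof through the division by $\beta_E$ in Lemma~\ref{lem:shift}, and some such assumption is necessary. Over a field of characteristic $p$, the $p$ hyperplanes $x_1+\cdots+x_n=b$, for $b=0,\ldots,p-1$, form an essential cover of $\{0,1\}^n$ whenever $n\ge p-1$. It would be interesting to know how large $p$ must be, in terms of $n$, for Corollary~\ref{cor:en} to remain valid.

Finally, our argument gives no efficient way of finding the point in Corollary~\ref{cor:avoid}, although its hypothesis can be tested by a matching algorithm. For rational data, can such a point be found in polynomial time? An elementary proof of Theorem~\ref{thm:partial} might be a first step.

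\end{document}
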